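\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Counting nodes of threefolds on polar surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\OO}{{\cal O}}

\begin{abstract}
We prove that a complex hypersurface of degree $d\geq 6$ in $\PP^n$, $n\geq 3$,
has at most $\frac49 d(d-1)^{n-1}$ isolated singular points. For threefolds in
$\PP^4$ this improves Varchenko's spectral bound of 1983 in every degree
$d\geq 15$, and shows that the spectral bound is not asymptotically sharp. For
simple singularities we obtain a weighted inequality, valid for $d\geq4$. The
proofs apply Miyaoka's inequality to a subsheaf of the cotangent bundle of a
polar surface.
\end{abstract}

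\section{Introduction}

It is a classical problem to find the largest number $N_n(d)$ of nodes
(ordinary double points) on a hypersurface of degree $d$ in $\PP^n$ with no
other singularities. The formula for the degree of the dual variety gives
$N_n(d)\leq\frac12 d(d-1)^{n-1}$; see \cite{Br} for bounds of this kind. In 1983
Varchenko \cite{Va} used the semicontinuity of the spectrum to prove Arnold's
conjecture that $N_n(d)$ is at most
$$ Ar_n(d)=\#\Big\{(k_0,\dots,k_n)\in\{1,\dots,d-1\}^{n+1}\ \Big|\
\textstyle\sum k_i=\lfloor nd/2\rfloor+1\Big\}. $$
For surfaces this number grows like $\frac{23}{48}d^3$. A year later Miyaoka
\cite{Mi} obtained the asymptotically better bound
$N_3(d)\leq\frac49d(d-1)^2$ for $d\geq4$. His argument uses that a node on a
surface is a quotient singularity, which is false in higher dimension. For
$n\geq4$ Varchenko's bound has, to our knowledge, remained the best general one
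(see \cite{vS}, \cite{SLS}, and \cite{vS2} for a survey).

The first case left open is that of threefolds, where
\begin{equation}\label{eq:arnold}
Ar_4(d)=\binom{2d}{4}-5\binom{d+1}{4}=\frac{1}{24}\,d(d-1)(11d^2-27d+22).
\end{equation}
This bound is attained by the Segre cubic (10 nodes) and the Burkhardt quartic
(45 nodes). In degree 5 it equals 135, and van Straten \cite{vS} constructed a
quintic with 130 nodes. For large $d$, Chmutov's polynomials \cite{Ch} give
threefolds with $\frac{7}{18}d^4+O(d^3)$ nodes. We will answer the question
whether the constant $\frac{11}{24}$ in (\ref{eq:arnold}) is the right one: it
is not.

All varieties in this paper are complex. An isolated singular point of $X$ is
an isolated point of the singular locus of $X$. This locus may have components
of positive dimension as well. The main result is the following:

\begin{theorem}\label{main}
Let $X$ be a reduced hypersurface of degree $d\geq6$ in $\PP^n$, $n\geq3$. Then
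$X$ has at most $\frac49\,d(d-1)^{n-1}$ isolated singular points.
\end{theorem}

By (\ref{eq:arnold}) we have
$$Ar_4(d)-\tfrac49d(d-1)^3=\tfrac1{72}\,d(d-1)(d^2-17d+34),$$
which is positive for $d\geq15$. So we obtain:

\begin{corollary}
For every $d\geq15$ one has $N_4(d)\leq\frac49d(d-1)^3<Ar_4(d)$. In particular
$$\limsup_{d\to\infty}\frac{N_4(d)}{d^4}\leq\frac49<\frac{11}{24}.$$
\end{corollary}

We do not determine the exact growth of $N_4(d)$. For nodes in $\PP^n$ with
$n\geq5$, Varchenko's bound remains the better one for large $d$.

Theorem \ref{main} will be proven in Section 2. A general linear section of $X$
misses the isolated singular points, but a polar surface passes through all of
them. For $n=4$ this surface is the ramification divisor of a general
projection $X\to\PP^3$. Applying the orbifold Miyaoka inequality to the surface
itself only gives the useless estimate $\frac{10}{9}d^4$. We apply the
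inequality instead to the subsheaf of its cotangent bundle which is generated
by the differentials of the projection. The Chern classes of this subsheaf have
the same form as those of a surface of degree $d$ in $\PP^3$.

In Section 3 we treat the special case of simple singularities, where each
point can be counted with a weight. A simple singularity of type $A_k$, $D_k$ or
$E_k$ is obtained by adding squares of new variables to the equation of a
surface singularity $\CC^2/\Gamma$, with $\Gamma\subset SL_2(\CC)$ finite. We call
$k$ its Milnor number and $\Gamma$ its group.

\begin{theorem}\label{simple}
Let $X$ be a hypersurface of degree $d\geq4$ in $\PP^n$, $n\geq3$, whose only
singularities are simple singularities $x_1,\dots,x_N$, with Milnor numbers $k_i$
and groups $\Gamma_i$. Then
$$\sum_{i=1}^N\Big(k_i+1-\frac1{|\Gamma_i|}\Big)\leq\frac23\,d(d-1)^{n-1}.$$
\end{theorem}

For $n=3$ this is Miyaoka's result \cite{Mi}. A node has weight $\frac32$, so
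$N_n(d)\leq\frac49d(d-1)^{n-1}$ holds for all $d\geq4$.

\section{Proof of Theorem 1}

We will use Miyaoka's inequality in the following form (see \cite{Mi}, Remark
4.18, where a slightly stronger inequality is given, and Remark \ref{higgs}
below).

\begin{theorem}\label{Miyaoka}
Let $S$ be a smooth projective surface and $B$ a reduced divisor on $S$ with
simple normal crossings, possibly zero. Let
${\cal F}\subset\Omega^1_S(\log B)$ be a locally free subsheaf of rank 2 such that
$c_1({\cal F})$ is pseudo-effective. Then $c_1({\cal F})^2\leq3c_2({\cal F})$.
\end{theorem}

Let us fix some notation. Let $X\subset\PP^n$, $n\geq3$, be a reduced hypersurface
with equation $F(y_0,\dots,y_n)=0$ of degree $d$, and put
$F_j=\partial F/\partial y_j$. Two components of $X$ meet in a set of positive
dimension, so an isolated singular point lies on exactly one component. Fix a
component $Y$, of degree $e$, and let $x_1,\dots,x_N$ be the isolated singular
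points of $X$ which lie on $Y$. We assume that $N\geq1$.

Choose a projective resolution $\nu:\tilde Y\to Y$, which is an isomorphism over
$Y\setminus Sing(X)$, with the following two properties:
\begin{itemize}
\item the ideal sheaf defined by $F_0,\dots,F_n$ pulls back to $\OO(-Z)$, where $Z$ is
an effective divisor whose support has simple normal crossings;
\item the maximal ideal of $x_i$ pulls back to $\OO(-D_i)$, where $D_i$ is an
effective divisor.
\end{itemize}
Put $D=\sum D_i$. Since the $F_j$ vanish at the points $x_i$, we have $D\leq Z$.
Denote the pull-back of the hyperplane class by $H$, and put
$$A=(d-1)H-Z.$$

Let $V=H^0(\PP^n,\OO(1))$. The expression $\sum F_j\,y_j$ defines a map
$\OO(-(d-1)H)\to V\otimes\OO_{\tilde Y}$, which extends to the inclusion of a
subbundle
\begin{equation}\label{eq:gauss}
\OO(-A)\subset V\otimes\OO_{\tilde Y}.
\end{equation}
This subbundle defines the Gauss map $\gamma:\tilde Y\to\PP(V)$, where $\PP(V)$ is
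the space of lines in $V$. We have $\gamma^*\OO(1)=\OO(A)$, so $A$ is nef. By
Euler's identity, the linear forms in the line $\gamma(p)$ vanish at $\nu(p)$.

The proof of Theorem \ref{main} needs two lemmas, whose proofs are postponed.
The first is a standard comparison of mixed multiplicities, of the kind studied
by Teissier \cite{Te}. The second provides the sheaf to which Theorem
\ref{Miyaoka} will be applied.

\begin{lemma}\label{local}
Put $a_i=D_i\cdot A^{n-2}$ and $b_i=-D_i^2\cdot A^{n-3}$. Then $a_i\geq b_i\geq2$.
\end{lemma}

\begin{lemma}\label{polar}
Let $W\subset V$ be a general subspace of dimension 4, and let
$S=\gamma^{-1}(\PP(W))$. Denote the restrictions of $A$, $H$ and $D$ to $S$ by the
same letters.

$i$) $S$ is a smooth irreducible surface of class $A^{n-3}$, not contained in the
support of $Z$. The divisor $B=(D|_S)_{red}$ has simple normal crossings.

$ii$) The linear forms in $W$ have no common zero on $\nu(S)$, and define a
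generically finite morphism $\pi:S\to\PP^3$.

$iii$) The subbundle (\ref{eq:gauss}) induces a subbundle
$\OO(-A-H)\subset\pi^*\Omega^1_{\PP^3}$. The quotient bundle $G$ satisfies
\begin{equation}\label{eq:chern}
c_1(G)=A-3H,\qquad 3c_2(G)-c_1(G)^2=2A^2.
\end{equation}

$iv$) The differential of $\pi$ induces an injection $\theta:G\to\Omega^1_S$, which
extends to an injection $G(D)\to\Omega^1_S(\log B)$.
\end{lemma}

{\it Proof of Theorem \ref{main}:} It is sufficient to show that
$N\leq\frac49e(d-1)^{n-1}$, since the degrees of the components of $X$ add up to
$d$. Let $S$ be as in Lemma \ref{polar}, and put $t=d-1\geq5$. Unless stated
otherwise, intersection numbers are taken on $S$. Put
$$h=H^2,\qquad a=A\cdot D=\sum a_i,\qquad b=-D^2=\sum b_i.$$
Then $H\cdot D=0$ and $h>0$. By Lemma \ref{local} we have $a\geq b\geq2N$.

The divisors $A$ and $H$ are nef, and $tH-A=Z\geq D\geq 0$. It follows that
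\begin{equation}\label{eq:upper}
A^2+a\ \leq\ A\cdot(A+Z)\ =\ t\,A\cdot H\ \leq\ t^2h.
\end{equation}
For the same reason, replacing the factors $A$ by $tH$ one at a time in the
product $H^2\cdot A^{n-3}$ on $\tilde Y$, we get $h\leq e\,t^{n-3}$. So the theorem
will follow once we have shown that
\begin{equation}\label{eq:goal}
a\leq\tfrac89\,t^2h.
\end{equation}

Suppose that (\ref{eq:goal}) is false. We first check that the divisor
$L=A-3H+D$ is big. Using $A^2\geq0$, $A\cdot H\leq th$ and $a\geq b$, we find
\begin{align*}
L^2&=A^2-6A\cdot H+9h+2a-b\ \geq\ a-6th+9h\\
&>\big(\tfrac89t^2-6t+9\big)h\ =\ \tfrac19(2t-9)(4t-9)h\ >\ 0.
\end{align*}
By (\ref{eq:upper}) we also have $A\cdot H\geq a/t$, so
$$L\cdot H=A\cdot H-3h>\big(\tfrac89t-3\big)h>0.$$
As $H$ is nef, the Riemann--Roch theorem shows that $L$ is big.

Next we twist $G$ by half of $D$. By Kawamata's covering lemma (see \cite{Laz},
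Proposition 4.1.12) there are a smooth projective surface $S'$ and a finite
surjective morphism $\tau:S'\to S$ such that $\tau^*D=2D'$ for an effective divisor
$D'$, and such that $B'=(\tau^*B)_{red}$ has simple normal crossings. Put
${\cal F}=(\tau^*G)(D')$. By Lemma \ref{polar},
$${\cal F}\subset\tau^*(G(D))\subset\tau^*\Omega^1_S(\log B)\subset\Omega^1_{S'}(\log B').$$
Moreover $c_1({\cal F})=\tau^*L$ is big, so Theorem \ref{Miyaoka} applies to
${\cal F}$.

Twisting a bundle $E$ of rank 2 by a divisor $T$ changes $3c_2-c_1^2$ by
$-c_1(E)\cdot T-T^2$. Together with (\ref{eq:chern}) this gives
$$0\ \leq\ \frac{3c_2({\cal F})-c_1({\cal F})^2}{\deg\tau}
\ =\ 2A^2-\frac12(A-3H)\cdot D-\frac14D^2\ =\ 2A^2-\frac a2+\frac b4.$$
Since $b\leq a$, we conclude that $A^2\geq a/8$. Now (\ref{eq:upper}) gives
$\frac98a\leq t^2h$, contrary to our assumption. This proves (\ref{eq:goal}) and
the theorem.\\

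{\it Proof of Lemma \ref{local}:} Let $Z_i$ be the part of $Z$ supported on the
fiber $\nu^{-1}(x_i)$. As $x_i$ is isolated in $Sing(X)$, the divisor $Z-Z_i$ is
disjoint from this fiber. So $A$ and $-Z_i$ have the same restriction to the
fiber, and this restriction is nef. The restriction of $-D_i$ to the fiber is
nef too, because $\OO(-D_i)$ is generated there by the pull-backs of generators
of the maximal ideal.

For $0\leq j\leq n-2$ consider the intersection number
$$u_j=D_i\cdot(-D_i)^j\cdot(-Z_i)^{n-2-j}$$
on $\tilde Y$. Then $u_0=a_i$ and $u_1=b_i$. The divisor $Z_i-D_i$ is effective and
supported on the fiber, so for $j\leq n-3$ we have
$$u_j-u_{j+1}=(Z_i-D_i)\cdot(-D_i)^{j+1}\cdot(-Z_i)^{n-3-j}\geq0.$$
Finally, $u_{n-2}=D_i\cdot(-D_i)^{n-2}$ is the multiplicity of $X$ at $x_i$ (see
\cite{Fu}, Section 4.3), which is at least 2. Thus
$a_i\geq b_i\geq u_{n-2}\geq2$.\\

{\it Proof of Lemma \ref{polar}:} $i$) By Lemma \ref{local} the class $A^{n-2}$
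is not numerically zero, so $\gamma(\tilde Y)$ has dimension at least $n-2$. The
subspace $\PP(W)$ has codimension $n-3$ in $\PP(V)$. By Bertini's theorems (see
\cite{Jo}, Th\'eor\`eme 6.10), its inverse image $S$ is a smooth irreducible
surface. The smoothness statement, applied to the components of $Z$ and to
their intersections, shows that $S$ meets all of these transversally.

$ii$) For $p\in\tilde Y$, let $V_p\subset V$ be the hyperplane of forms vanishing at
$\nu(p)$. It contains the line $\gamma(p)$. The point $p$ lies on $S$ and is a common
zero of $W$ if and only if $\gamma(p)\subset W\subset V_p$. For $n=3$ this is
impossible. For $n\geq4$ and fixed $p$, such subspaces $W$ form a Grassmannian of
dimension $3(n-4)$. Letting $p$ vary, we obtain a family of dimension at most
$4n-13$, whereas the Grassmannian of all $W$ has dimension $4n-12$. So a general
$W$ has no common zero on $S$, and defines a morphism $\pi$ with
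$\pi^*\OO(1)=\OO(H)$. By $i$), $\nu$ maps $S$ birationally onto a surface. Hence
$H^2>0$ on $S$, and $\pi$ is generically finite.

$iii$) By the definition of $S$, the restriction of (\ref{eq:gauss}) to $S$ is a
subbundle of $W\otimes\OO_S$. Twist it by $\OO(-H)$ and consider the Euler
sequence
$$0\longrightarrow\pi^*\Omega^1_{\PP^3}\longrightarrow W\otimes\OO_S(-H)
\longrightarrow\OO_S\longrightarrow0.$$
The forms in $\gamma(p)$ vanish at $\nu(p)$, so $\OO(-A-H)$ maps to zero in $\OO_S$.
It is therefore a subbundle of $\pi^*\Omega^1_{\PP^3}$. The quotient $G$ has rank 2
and total Chern class $(1-H)^4/(1-A-H)$. Thus
$$c_1(G)=A-3H,\qquad c_2(G)=A^2-2A\cdot H+3H^2,$$
and (\ref{eq:chern}) follows.

$iv$) The inclusion $W\subset V$ identifies $\pi^*\Omega^1_{\PP^3}$ with a subbundle
of $(\nu^*\Omega^1_{\PP^n})|_S$, compatibly with the maps of both bundles to
$\Omega^1_S$. Away from $Z$, the subbundle $\OO(-A-H)$ is the conormal bundle of $X$
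in $\PP^n$. As $\nu(S)\subset X$, it maps to zero in $\Omega^1_S$, first away from $Z$
and hence everywhere. So the differential of $\pi$ factors through a map
$\theta:G\to\Omega^1_S$. This map is generically surjective, because $\pi$ is
generically finite. Since $G$ is locally free of rank 2, $\theta$ is injective.

Now let $q\in S$ be a point with $\nu(q)=x_i$. By $ii$) there is a basis
$w_0,\dots,w_3$ of $W$ such that $w_0(x_i)\neq0$, while $w_1,w_2,w_3$ vanish at $x_i$.
Near $q$, the image of $\theta$ is generated by the differentials of the functions
$w_j/w_0$, $j=1,2,3$. These functions lie in the maximal ideal of $x_i$. So on $S$
we can write $w_j/w_0=sg_j$, where $s$ is a local equation of $D$ and $g_j$ is
regular at $q$. Then
$$d(sg_j)=s\Big(dg_j+g_j\frac{ds}{s}\Big)\in s\cdot\Omega^1_S(\log B).$$
Hence $\theta$ maps $G$ into $\Omega^1_S(\log B)(-D)$, as required.

\begin{remark}\label{higgs}{\rm
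For the reader's convenience we recall the known derivation of Theorem
\ref{Miyaoka} from the theory of Higgs bundles (compare \cite{Lan}). Write $c_i$
for $c_i({\cal F})$ and fix an ample polarization. The inclusion
${\cal F}\subset\Omega^1_S(\log B)$ makes ${\cal F}\oplus\OO_S$ into a graded
logarithmic Higgs bundle. A slope semistable logarithmic Higgs bundle of rank
$r$ satisfies $(r-1)c_1^2\leq2rc_2$ (see \cite{Mo}, \cite{Lan}), and for $r=3$ this
is the assertion.

Suppose that ${\cal F}\oplus\OO_S$ is not semistable. Its maximal destabilizing
subsheaf is graded and contains $\OO_S$. As $c_1$ has nonnegative degree, this
subsheaf has the form $\OO(M)\oplus\OO_S$, where $\OO(M)\subset{\cal F}$ is saturated
and $R=3M-2c_1$ has positive degree. Then $c_2\geq M\cdot(c_1-M)$, so
$$3c_2-c_1^2\geq-\tfrac14(3M^2+R^2).$$
By the Bogomolov--Sommese theorem, $\Omega^1_S(\log B)$ contains no big line
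bundle, so $M$ is not big. As $3M=R+2c_1$ and $c_1$ is pseudo-effective, $R$ is not
big either. Both divisors have positive degree, so $M^2\leq0$ and $R^2\leq0$. The
inequality follows.}
\end{remark}

\begin{remark}{\rm
Points of higher multiplicity can be counted with a larger weight. Suppose
that the only singularities of $X$ are $N$ ordinary points of multiplicity
$m\geq3$, and that $2d\geq3m-1$. Take for $\nu$ the blow-up of these points. Then
$Z=(m-1)D$, and on $S$ we have
\begin{gather*}
a=Nm(m-1)^{n-2},\qquad b=Nm(m-1)^{n-3},\\
A^2=d(d-1)^{n-1}-Nm(m-1)^{n-1}.
\end{gather*}
The class
$$c_1(G(D))=\frac{(m-3)A+(2d-3m+1)H}{m-1}$$
is nef. So Theorem \ref{Miyaoka} applies to $G(D)$ itself, and gives
$2A^2\geq a-b$. This means that
$$N\leq\frac{2\,d(d-1)^{n-1}}{m^2(2m-3)(m-1)^{n-3}}.$$
For example, a threefold of degree $d\geq4$ in $\PP^4$ with only ordinary triple
points has at most $\frac1{27}d(d-1)^3$ of them.}
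\end{remark}

\section{Proof of Theorem 2}

Now let $X$ have only simple singularities $x_1,\dots,x_N$, with $N\geq1$. Then $X$
is irreducible, and we keep the notation of Section 2 with $Y=X$. We will see
that the polar surface has quotient singularities at the points $x_i$. To get
the right weights, we extend $G$ over these points on the local uniformizations,
instead of on a resolution.

In order to pass from the uniformizations to a global covering, we use the
following result (see \cite{EHKV}, Theorem 2.18, and \cite{KV}, Theorem 2.1).

\begin{theorem}\label{cover}
Let ${\cal P}$ be a smooth separated Deligne--Mumford stack of finite type over
$\CC$, with trivial generic stabilizer and projective coarse moduli space. Then
there is a finite flat surjective morphism from a smooth projective scheme to
${\cal P}$.
\end{theorem}

The weights come from the following computation, which we carry out after the
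proof of the theorem.

\begin{lemma}\label{length}
Let $\{g=0\}\subset(\CC^3,0)$ be a simple surface singularity with Milnor number
$k$ and group $\Gamma$, and let $\rho:(\CC^2,0)\to\{g=0\}$ be the quotient map. The
pull-backs under $\rho$ of the three partial derivatives of $g$ generate an ideal
of colength $(k+1)|\Gamma|-1$ in $\OO_{\CC^2,0}$.
\end{lemma}

{\it Proof of Theorem \ref{simple}:} Take a general $W$, and choose coordinates
such that $W$ is spanned by $y_0,\dots,y_3$ and $y_0(x_i)\neq0$ for all $i$. Consider
the subscheme
$$P=\{F=F_4=\dots=F_n=0\}\subset\PP^n.$$
Away from the points $x_i$ it is isomorphic to $S\setminus Z$, so it is a smooth
surface there. By Lemma \ref{polar}, $y_0,\dots,y_3$ have no common zero on $P$.
We denote the resulting morphism $P\to\PP^3$ by $\pi$ again.

Let us describe $P$ near $x_i$. Put $y_0=1$, write $y=(y_1,y_2,y_3)$ and
$z=(y_4,\dots,y_n)$, and let $f(y,z)$ be the affine equation of $X$. The Hessian of
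$f$ at a simple singularity has rank at least $n-2$. As $W$ is general, the
$z$-directions form a general subspace of dimension $n-3$ in the tangent space
at $x_i$. So the Hessian is nondegenerate on this subspace, and near $x_i$ the
equations $\partial f/\partial z=0$ define a graph $z=\phi(y)$. Put
$g(y)=f(y,\phi(y))$.

By the Morse lemma with parameters, $f$ is equivalent to the sum of $g$ and $n-3$
squares of new variables. By the uniqueness in the splitting lemma, $\{g=0\}$ is
a simple surface singularity of the same type as $x_i$. The map $\pi$ identifies
the germ $(P,x_i)$ with $\{g=0\}$. On this germ,
$\partial f/\partial y_j=\partial g/\partial y_j$ for $j=1,2,3$.

Thus $P$ is a normal complete intersection surface with $H^2=d(d-1)^{n-3}$, and
its singularities are the quotient singularities $\CC^2/\Gamma_i$ at the points
$x_i$. Let ${\cal P}$ be the associated smooth stack. It is isomorphic to $P$ away
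from the $x_i$, and has local model $[\CC^2/\Gamma_i]$ at $x_i$.

On $P$ we have $\sum_{j=0}^3y_jF_j=0$. So $(F_0,\dots,F_3)$ defines a map
$\pi^*T_{\PP^3}\to\OO_P(dH)$, which is surjective away from the $x_i$. Pulling back
to ${\cal P}$, we get an exact sequence
\begin{equation}\label{eq:stack}
0\longrightarrow{\cal K}\longrightarrow\pi^*T_{\PP^3}\longrightarrow\OO(dH)
\longrightarrow{\cal Q}\longrightarrow0.
\end{equation}
The sheaf ${\cal K}$ is reflexive of rank 2 on a smooth stack of dimension 2, so it
is locally free. The sheaf ${\cal Q}$ is supported at the points $x_i$. By Lemma
\ref{length}, its pull-back to the chart $\CC^2$ at $x_i$ has length
$(k_i+1)|\Gamma_i|-1$.

Away from the $x_i$, the dual bundle ${\cal K}^\vee$ is the bundle $G$ of Lemma
\ref{polar}. The injection $\theta$ extends over these points, since they have
codimension 2 and both sheaves involved are locally free. We obtain an
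injection ${\cal K}^\vee\to\Omega^1_{\cal P}$.

By Theorem \ref{cover} there is a finite flat surjective morphism
$\sigma:S'\to{\cal P}$, where $S'$ is a smooth projective surface, which we may take
to be connected. Let $\delta$ be its degree, and put
${\cal F}=\sigma^*{\cal K}^\vee$. The composition
${\cal F}\to\sigma^*\Omega^1_{\cal P}\to\Omega^1_{S'}$ is injective, because $\sigma$ is
generically \'etale.

As $\sigma$ is flat, the pull-back of (\ref{eq:stack}) to $S'$ is exact. The sheaf
$\sigma^*{\cal Q}$ has length $\delta\Sigma$, where
$$\Sigma=\sum_{i=1}^N\frac{(k_i+1)|\Gamma_i|-1}{|\Gamma_i|}$$
is the left hand side of the inequality to be proven. Computing Chern classes
from this sequence, we find
$$c_1({\cal F})=(d-4)\,\sigma^*H,\qquad
c_2({\cal F})=\delta\big((d^2-4d+6)H^2-\Sigma\big).$$
Since $d\geq4$, the class $c_1({\cal F})$ is nef. Theorem \ref{Miyaoka}, with $B=0$,
now gives
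$$3\Sigma\leq\big(3(d^2-4d+6)-(d-4)^2\big)H^2=2(d-1)^2H^2=2d(d-1)^{n-1}.$$
This proves the theorem.\\

{\it Proof of Lemma \ref{length}:} The Jacobian ideal of the surface does not
depend on the choice of coordinates and equation. So we may assume that $\rho$ is
given by Klein's homogeneous invariants $p_1,p_2,p_3\in R=\CC[u,v]$, of degrees
$w_1,w_2,w_3$, and that $g$ is the relation between them, of weighted degree $c$.
These degrees are listed in the table below.

The forms $q_j=(\partial_jg)(p_1,p_2,p_3)$ have degree $c-w_j$, and the origin is
their only common zero. Differentiating $g(p_1,p_2,p_3)=0$ with respect to $u$ and
$v$ gives two syzygies between the $q_j$, both of total degree $c-1$. They are
linearly independent at every point other than the origin, since $\rho$ is an
immersion there. The module of syzygies is free of rank 2, so these two
syzygies form a basis of it. We obtain a graded resolution
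$$0\longrightarrow R(1-c)^2\longrightarrow\bigoplus_{j=1}^3R(w_j-c)
\longrightarrow R\longrightarrow R/(q_1,q_2,q_3)\longrightarrow0.$$
Evaluating the Hilbert series at 1 shows that the colength is
$$\ell=(c-1)^2-\frac12\sum_{j=1}^3(c-w_j)^2.$$
The values are as follows:
$$\begin{array}{c|c|c|c|c}
\mbox{type}&|\Gamma|&(w_1,w_2,w_3)&c&\ell\\ \hline
A_k&k+1&(2,k+1,k+1)&2k+2&k^2+2k\\
D_k&4k-8&(4,2k-4,2k-2)&4k-4&4k^2-4k-9\\
E_6&24&(6,8,12)&24&167\\
E_7&48&(8,12,18)&36&383\\
E_8&120&(12,20,30)&60&1079
\end{array}$$
In each case $\ell=(k+1)|\Gamma|-1$.

\begin{remark}{\rm
A hypersurface with $N$ nodes and no other singularities has class
$d(d-1)^{n-1}-2N$. So for $d\geq4$, Theorem \ref{simple} says that nodes can never
reduce the class to less than one ninth of the class of a smooth hypersurface
of the same degree. Equality holds for the Kummer quartic surface. The
Burkhardt quartic has 45 nodes, while the theorem allows 48.}
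\end{remark}

\end{document}
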